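\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\newtheorem{Conj}{Conjecture}
\newtheorem{Problem}[Conj]{Problem}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\area}{area}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\UU}{\mathcal{U}}

\begin{document}
\title[Left-orderable groups with positive first $L^2$-Betti number]{Finitely generated left-orderable groups with positive first $L^2$-Betti number are acylindrically hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated left-orderable group with positive first $L^2$-Betti number is acylindrically hyperbolic. We assume neither a finite presentation nor the Atiyah conjecture. More generally, a finitely generated group with positive first $L^2$-Betti number is acylindrically hyperbolic unless its integral group ring has non-zero elements of arbitrarily small von Neumann rank. The main tool is a construction, based on winding numbers, that turns pairs of $\ell^2$-cocycles into finitely supported elements of the group ring.
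\end{abstract}

\maketitle

\section{Introduction}
The first $L^2$-cohomology of a group controls much of its subgroup structure. Jaikin-Zapirain \cite{Ja24} made this precise for free groups by means of the $L^2$-closure of a subgroup, and deduced that compressed subgroups are inert; see \cite{JKS26} for an extension to free-by-cyclic groups. These arguments are carried out over a division ring, so they depend on the strong Atiyah conjecture. That conjecture holds for locally indicable groups \cite{JL20}, but it is open for left-orderable groups. In this paper we obtain a structure theorem from a much weaker input, which concerns single elements of the group ring instead of matrices.

A group with positive first $L^2$-Betti number $b_1^{(2)}$ is expected to resemble a free product. Peterson and Thom \cite{PT11} proved that it contains a non-abelian free subgroup, provided that non-zero elements of $\Z[G]$ act injectively on $\ell^2(G)$. By a theorem of Linnell \cite{Li92}, this applies to left-orderable groups. Osin \cite{Os15} obtained the much stronger conclusion of acylindrical hyperbolicity for finitely presented groups that virtually map onto $\Z$. Finite generation alone is not enough, since there are finitely generated torsion groups \cite{Os09} and simple groups \cite{OT13} with $b_1^{(2)}>0$. We show that it is enough for left-orderable groups.

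\begin{teo}\label{main}
Let $G$ be a finitely generated, virtually left-orderable group with $b_1^{(2)}(G)>0$. Then $G$ is acylindrically hyperbolic.
\end{teo}

The {\bf rank} $\rk(a)$ of $a\in\Z[G]$ is the von Neumann dimension of the closure of $\CC[G]a$ in $\ell^2(G)$. We put
\[
\rho(G)=\inf\{\rk(a)\colon 0\ne a\in\Z[G]\},
\]
and we say that $G$ has a {\bf rank gap} if $\rho(G)>0$. The hypothesis of Peterson and Thom says that $\rho(G)=1$.

Let $\UU(G)$ be the ring of affiliated operators. A {\bf cocycle} is a map $b\colon G\to\UU(G)$ with $b(gh)=b(g)+gb(h)$. It is {\bf inner} on a subgroup $L$ if there is $\zeta\in\UU(G)$ with $b(g)=(g-1)\zeta$ for all $g\in L$. Theorem \ref{main} follows from an alternative for arbitrary subgroups.

\begin{teo}\label{alternative}
Let $G$ be a countable group with a rank gap, generated by a subgroup $H$ together with a finite set. Then every subgroup $L$ of $G$ satisfies one of the following.
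\begin{enumerate}
\item Every cocycle $G\to\UU(G)$ that vanishes on $H$ is inner on $L$.
\item $L\cap H$ is finite, and every finitely generated subgroup of $L$ is virtually $\Z^k$ for some $k\le2$.
\item $L$ is acylindrically hyperbolic.
\end{enumerate}
\end{teo}

Call $H$ {\bf $L^2$-dense} in $G$ if no non-zero cocycle $G\to\UU(G)$ vanishes on $H$. Such cocycles are the $\Q[G]$-homomorphisms from $I_{\Q[G]}/\Q[G]I_{\Q[H]}$ to $\UU(G)$, where $I$ denotes the augmentation ideal. Thus $H$ is $L^2$-dense exactly when its $L^2$-closure, in the sense of \cite{Ja24}, is $G$.

\begin{cor}\label{dense}
Let $G$ and $H$ be as in Theorem \ref{alternative}, with $H$ infinite. Then $H$ is $L^2$-dense in $G$ or $G$ is acylindrically hyperbolic.
\end{cor}

Osin and Thom \cite{OT13} conjectured that a torsion-free group which is normally generated by $n$ elements has $b_1^{(2)}\le n-1$. Fisher and Lodha \cite{FL26} gave counterexamples that are not finitely generated. For finitely generated groups the conjecture predicts that torsion-free simple groups have $b_1^{(2)}=0$. We confirm this prediction in the left-orderable case.

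\begin{cor}\label{simple}
Let $G$ be a finitely generated left-orderable group. If $G$ is not SQ-universal (for example, if it is simple), or if its bounded cohomology $H^2_b(G,\R)$ is finite-dimensional, then $b_1^{(2)}(G)=0$.
\end{cor}

We also obtain a statement with no hypothesis on the group ring.

\begin{cor}\label{small}
Let $G$ be a finitely generated group with $b_1^{(2)}(G)>0$. Then $G$ is acylindrically hyperbolic or $\Z[G]$ has non-zero elements of arbitrarily small rank.
\end{cor}

Let us explain the difficulty. If we impose the relations of $G$ one at a time, the dimension of the space of solutions of the cocycle equations decreases. The Atiyah conjecture would force this process to stop after finitely many steps. However, each drop is a difference of ranks of matrices, and a rank gap says nothing about such differences.

We get around this as follows. Two $\ell^2$-cocycles define a map from the Cayley graph to the plane. Around almost every point, only finitely many translates of a given relation wind, so their winding numbers form an element of $\Z[G]$. We prove that if the earlier relations do not wind around the point, then the rank of this element is a lower bound for the drop. Hence finitely many relations account for all winding (Theorem \ref{screen}). This is the main contribution of the paper. The rest of the proof uses those relations in place of a finite presentation. It combines the classical length--area method (see \cite{Ah73}), the potential theory of electrical networks (see \cite{LP16}), and standard arguments about isometries of hyperbolic spaces \cite{Gr87}.

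Section \ref{prelim} collects the background. The proofs are in Section \ref{proofs}, and Section \ref{final} describes what our method leaves open.

\section{Preliminaries}\label{prelim}

\subsection{The von Neumann dimension}
All groups are countable. We write $\mathcal N(G)$ for the von Neumann algebra of $G$, so that $\mathcal N(G)\subseteq\ell^2(G)\subseteq\UU(G)$. We write $\dim_G$ for the von Neumann dimension of a closed subspace of $\ell^2(G)^n$ that is invariant under left translations. If $T\colon U\to W$ is a bounded equivariant map between such spaces, then
\begin{equation}\label{additive}
\dim_GU=\dim_G\ker T+\dim_G\overline{\im T}
\quad\text{and}\quad
\dim_G\overline{\im T}=\dim_G\overline{\im T^*}.
\end{equation}
These facts can be found in \cite{Lu02}, as can the vanishing of $b_1^{(2)}$ for amenable groups. We will also use that $b_1^{(2)}(G)$ is the dimension of $H^1(G,\UU(G))$ \cite[Section 2]{PT11}.

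The first part of the next lemma is due to Linnell \cite{Li92}.

\begin{lem}\label{gap}
If $G$ is left-orderable, then $\rho(G)=1$. If $G$ is any group and $N$ is a subgroup of finite index, then $\rho(G)\ge\rho(N)/[G:N]$.
\end{lem}
\begin{proof}
Let $0\ne a\in\Z[G]$. After a left translation, we may assume that $1$ is the least element of the support of $a$. Let $U_g$ be the closed span of $\{ha\colon h>g\}$. Every vector of $U_1$ vanishes at $1$, so the component $v$ of $a$ orthogonal to $U_1$ is non-zero. We have $gv\perp U_g$, and $hv\in U_g$ for $h>g$. Thus the translates of $v$ are pairwise orthogonal. They span a copy of $\ell^2(G)$ inside $\overline{\CC[G]a}$, and so $\rk(a)=1$.

For the second part, translate $a$ so that its restriction $a_0$ to $N$ is non-zero. The restriction map $\overline{\CC[G]a}\to\ell^2(N)$ is $N$-equivariant and its image contains $\CC[N]a_0$. Hence $[G:N]\rk(a)=\dim_N\overline{\CC[G]a}\ge\rho(N)$.
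\end{proof}

\subsection{Dirichlet functions}\label{dirichlet}
Let $G$ be generated by a subgroup $H$ and a finite set $S$. Let $X$ be the graph with vertex set $V=G/H$ and edge set $E=G\times S$, where the edge $e=(g,s)$ goes from $e^-=gH$ to $e^+=gsH$. We put $o=H\in V$. The graph $X$ is connected, though not necessarily locally finite, and $G$ acts freely on $E$.

A path $\pi$ may cross edges in either direction. We denote its length by $\ell(\pi)$ and the signed sum of its edges by $[\pi]\in\Z[E]$. If $e_1,\dots,e_\ell$ are the edges of $\pi$, then the freeness of the action gives
\begin{equation}\label{pathbound}
\sum_{g\in G}\Big(\sum_{i=1}^{\ell}|\theta(ge_i)|\Big)^2\le\ell(\pi)^2\|\theta\|^2
\qquad(\theta\in\ell^2(E)).
\end{equation}

For $f\colon V\to\R$ put $df(e)=f(e^+)-f(e^-)$. We call $f$ a {\bf Dirichlet function} if $df\in\ell^2(E)$. Let $Z\le\ell^2(E)$ be the closed span of the vectors $[\gamma]$, where $\gamma$ runs over the closed paths. The real vectors of $Z^\perp$ are exactly the differentials of Dirichlet functions.

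Let $P$ be the orthogonal projection onto $Z^\perp$. It commutes with $G$ and preserves real vectors. Given $x,y\in V$, choose a path $\pi$ from $y$ to $x$, and define $u_{x,y}$ by $du_{x,y}=P[\pi]$ and $u_{x,y}(y)=0$. This function does not depend on $\pi$, and every Dirichlet function $f$ satisfies
\begin{equation}\label{reproducing}
\langle df,du_{x,y}\rangle=f(x)-f(y).
\end{equation}
The {\bf free effective resistance} is the $G$-invariant symmetric function
\[
R(x,y)=\|du_{x,y}\|^2=u_{x,y}(x).
\]
For $\alpha<\beta$ we write $f^{[\alpha,\beta]}=\max\{\alpha,\min\{f,\beta\}\}$. The following properties are well known. We include proofs because $X$ may have vertices of infinite valence.

\begin{lem}\label{potential}
Let $u=u_{x,y}$ and $t\in\R$.
\begin{enumerate}
\item If $\{u>t\}$ is non-empty, then it contains $x$ and spans a connected subgraph. The same holds for $\{u<t\}$ with $y$ in place of $x$. In particular, $u(y)\le u\le u(x)$.
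\item $\|du^{[\alpha,\beta]}\|^2\le\beta-\alpha$.
\item $u_{x,y}(z)=\frac12\big(R(x,y)+R(z,y)-R(x,z)\big)$ for all $z\in V$, and $R$ is a pseudometric on $V$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that a component $C$ of the subgraph spanned by $\{u>t\}$ does not contain $x$. Let $f$ be equal to $u-t$ on $C$ and to $0$ elsewhere. If an edge has exactly one end in $C$, then $u\le t$ at its other end. It follows that $df(e)^2\le df(e)\,du(e)$ for every edge $e$. So $f$ is a Dirichlet function, and $\|df\|^2\le f(x)-f(y)\le0$ by \eqref{reproducing}. Then $f$ is constant, which is impossible because $f(x)=0$ and $f>0$ on $C$. The argument for $\{u<t\}$ is symmetric.

(2) The function $f=u^{[\alpha,\beta]}$ also satisfies $df(e)^2\le df(e)\,du(e)$. Hence $\|df\|^2\le f(x)-f(y)\le\beta-\alpha$.

(3) The formula follows from $u_{x,y}(z)=\langle du_{x,y},du_{z,y}\rangle$ and $du_{x,z}=du_{x,y}-du_{z,y}$. By (1), $u_{x,y}(z)\ge0$, which is the triangle inequality.
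\end{proof}

\begin{lem}\label{wpd}
Let $r\ge0$ and $R(x,y)>2r$. Then only finitely many $g\in G$ satisfy both $R(x,gx)\le r$ and $R(y,gy)\le r$.
\end{lem}
\begin{proof}
Put $\xi=du_{x,y}$. For such $g$ we have $\|g\xi-\xi\|=\|du_{gx,x}-du_{gy,y}\|\le2\sqrt r$. Therefore $\langle g\xi,\xi\rangle\ge R(x,y)-2r>0$. Since $G$ acts freely on $E$, the function $g\mapsto\langle g\xi,\xi\rangle$ vanishes at infinity.
\end{proof}

\subsection{Actions on hyperbolic spaces}
In a pseudometric space $(Y,d)$, put $(x|y)_p=\frac12(d(x,p)+d(y,p)-d(x,y))$. The space is {\bf $\delta$-hyperbolic} if
\[
(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta\qquad(p,x,y,z\in Y).
\]
We do not require it to be geodesic. Fix $o\in Y$. For isometries $g$ and $h$ we write $|g|=d(o,go)$ and $(g|h)=(go|ho)_o$. We say that $g$ is {\bf loxodromic} if $\inf_{n\ge1}|g^n|/n>0$. The next lemma is a form of Gromov's classification of actions \cite{Gr87}.

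\begin{lem}\label{nolox}
Let a group $L$ act by isometries on a $\delta$-hyperbolic pseudometric space, with no loxodromic elements. If $A\ge0$ and $g,h\in L$ satisfy $|g|,|h|\ge2A+4\delta+1$, then $(g|h)>A$.
\end{lem}
\begin{proof}
Put $B=A+\delta$. First consider a sequence $x_0,x_1,\dots$ such that
\[
(x_{i-1}|x_{i+1})_{x_i}\le B\quad\text{and}\quad d(x_{i-1},x_i)\ge2B+2\delta+1\qquad(i\ge1).
\]
We show by induction that $(x_0|x_{i+1})_{x_i}\le B+\delta$. This is clear for $i=1$. For $i\ge2$ the inductive hypothesis gives
\[
(x_{i-1}|x_0)_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>B+\delta,
\]
and we conclude by applying hyperbolicity at $x_i$ to $x_{i-1},x_0,x_{i+1}$. It follows that $d(x_0,x_{i+1})\ge d(x_0,x_i)+1$, and so $d(x_0,x_n)\ge n$.

Now suppose that $(g|h)\le A$. Since $g$ is not loxodromic, the sequence $g^io$ is not of the above kind. Hence $(g|g^{-1})>B$, and hyperbolicity gives $(g^{-1}|h)\le B$. In the same way $(h^{-1}|g)\le B$. But then $o,go,gho,ghgo,\dots$ is a sequence of the above kind, and $gh$ is loxodromic, a contradiction.
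\end{proof}

\begin{pro}\label{criterion}
Let $L$ act by isometries on a $\delta$-hyperbolic pseudometric space, and let $h\in L$ be loxodromic. Assume that for every $r>0$ there is $n$ such that only finitely many elements of $L$ move both $o$ and $h^no$ by at most $r$. Then $L$ is virtually cyclic or acylindrically hyperbolic.
\end{pro}
\begin{proof}
Pass to the metric quotient, and then to its injective hull. The hull is geodesic and hyperbolic, it contains the metric quotient isometrically, and the action extends to it \cite[Propositions 1.3 and 3.7]{La13}. Let $x$ be a point of the hull. An element that moves $x$ and $h^nx$ by at most $\varepsilon$ moves $o$ and $h^no$ by at most $\varepsilon+2d(x,o)$. So $h$ is a loxodromic WPD element. By \cite[Theorem 1.2]{Os16}, a group that acts on a geodesic hyperbolic space with such an element is virtually cyclic or acylindrically hyperbolic.
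\end{proof}

\section{Proof of the results}\label{proofs}
Throughout this section we use the notation of Subsection \ref{dirichlet}.

\subsection{Winding numbers}
A {\bf Dirichlet map} is a map $F=(f_1,f_2)\colon V\to\R^2$ whose coordinates are Dirichlet functions. We extend it affinely over the edges. A closed path $\gamma$ is then sent to a closed polygon, and we write $w_F(\gamma,q)$ for the winding number of this polygon around $q\in\R^2$. It is defined for all $\gamma$ when $q$ lies outside the null set $F(X)$.

Let $B_F(\gamma)$ be the smallest rectangle with sides parallel to the axes that contains the polygon. Then $|w_F(\gamma,q)|\le\ell(\gamma)$, and $w_F(\gamma,q)=0$ for $q\notin B_F(\gamma)$.

\begin{lem}\label{area}
For every Dirichlet map $F$ and every closed path $\gamma$,
\[
\sum_{g\in G}\area B_F(g\gamma)\le\ell(\gamma)^2\,\|df_1\|\,\|df_2\|.
\]
In particular, for almost every $q$, the sum $\sum_{g\in G}w_F(g\gamma,q)\,g$ belongs to $\Z[G]$.
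\end{lem}
\begin{proof}
Let $e_1,\dots,e_\ell$ be the edges of $\gamma$. The $j$th side of $B_F(g\gamma)$ has length at most $\sum_i|df_j(ge_i)|$. So the inequality follows from the Cauchy--Schwarz inequality and \eqref{pathbound}. By the Borel--Cantelli lemma, almost every point lies in only finitely many of the rectangles.
\end{proof}

Let $\mathcal C$ be a finite family of closed paths. Denote by $Z_{\mathcal C}\le Z$ the closed span of $\{g[\gamma]\colon g\in G,\ \gamma\in\mathcal C\}$. The period map
\[
T_{\mathcal C}\colon\ell^2(E)\to\ell^2(G\times\mathcal C),\qquad
(T_{\mathcal C}\theta)(g,\gamma)=\langle\theta,g[\gamma]\rangle,
\]
is equivariant, and it is bounded by \eqref{pathbound}. Let $Q_{\mathcal C}$ be the closure of its image. The closure of the image of $T_{\mathcal C}^*$ is $Z_{\mathcal C}$, so \eqref{additive} gives
\begin{equation}\label{QZ}
\dim_GQ_{\mathcal C}=\dim_GZ_{\mathcal C}.
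\end{equation}

The winding numbers around $q$ are the periods of the angle form centred at $q$. The pull-back of this form to $X$ need not be square-summable. Nevertheless, the following holds.

\begin{pro}\label{closed}
Let $F$ be a Dirichlet map. For almost every $q\in\R^2$, the finitely supported function $W_q(g,\gamma)=w_F(g\gamma,q)$ on $G\times\mathcal C$ belongs to $Q_{\mathcal C}$.
\end{pro}
\begin{proof}
Let $v\in Q_{\mathcal C}^\perp$. Since $v$ is bounded, Lemma \ref{area} shows that the series
\[
\Phi_v(q)=\langle W_q,v\rangle=\sum_{g\in G,\ \gamma\in\mathcal C}w_F(g\gamma,q)\,\overline{v(g,\gamma)}
\]
converges absolutely in $L^1(\R^2)$.

Let $\psi$ be a smooth real function on $\R^2$ with compact support. Put $\Psi(s,t)=\int_{-\infty}^s\psi(s',t)\,ds'$ and $\omega=\Psi\,dt$. Then $\Psi$ is bounded and $d\omega=\psi\,ds\wedge dt$. Let $\theta(e)$ be the integral of $\omega$ along the segment from $F(e^-)$ to $F(e^+)$. We have $|\theta(e)|\le\|\Psi\|_\infty|df_2(e)|$, and so $\theta\in\ell^2(E)$. By Green's formula for closed polygons,
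\[
\langle\theta,g[\gamma]\rangle=\int_{\R^2}\psi(q)\,w_F(g\gamma,q)\,dq.
\]
Consequently
\[
\int_{\R^2}\psi(q)\,\Phi_v(q)\,dq=\langle T_{\mathcal C}\theta,v\rangle=0.
\]
As $\psi$ is arbitrary, $\Phi_v=0$ almost everywhere. We conclude by letting $v$ run over a countable dense subset of $Q_{\mathcal C}^\perp$.
\end{proof}

\subsection{Screens}
We call a finite family $\mathcal C$ of closed paths a {\bf screen} if, for every Dirichlet map $F$ and almost every $q\in\R^2$, the condition
\begin{equation}\label{unseen}
w_F(g\gamma,q)=0\quad\text{for all $g\in G$ and $\gamma\in\mathcal C$}
\end{equation}
implies that $w_F(\sigma,q)=0$ for every closed path $\sigma$. For example, if $H=1$, the relators of a finite presentation on $S$ form a screen. The next theorem produces a screen from a rank gap alone.

\begin{teo}\label{screen}
If $\rho(G)>0$, then $X$ has a screen with at most $\dim_GZ/\rho(G)\le|S|/\rho(G)$ elements.
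\end{teo}
\begin{proof}
Suppose that a finite family $\mathcal C$, possibly empty, is not a screen. There are only countably many closed paths. Hence there are a Dirichlet map $F$, a closed path $\sigma$ and a set of positive measure of points $q$ for which \eqref{unseen} holds and $w_F(\sigma,q)\ne0$.

Put $\mathcal C'=\mathcal C\cup\{\sigma\}$. By Lemma \ref{area} and Proposition \ref{closed}, applied to $\mathcal C'$, we can choose $q$ in this set so that $W_q$ is finitely supported and lies in $Q_{\mathcal C'}$. With respect to the decomposition $\ell^2(G\times\mathcal C')=\ell^2(G\times\mathcal C)\oplus\ell^2(G)$ we have
\[
W_q=(0,a),\qquad 0\ne a=\sum_{g\in G}w_F(g\sigma,q)\,g\in\Z[G].
\]
The projection to the first summand maps $Q_{\mathcal C'}$ onto a dense subspace of $Q_{\mathcal C}$. Its kernel on $Q_{\mathcal C'}$ is closed and invariant and contains $(0,a)$, so it has dimension at least $\rk(a)$. By \eqref{additive} and \eqref{QZ},
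\[
\dim_GZ_{\mathcal C'}\ge\dim_GZ_{\mathcal C}+\rho(G).
\]
Start with the empty family and repeat this step. All the dimensions that occur are at most $\dim_GZ\le|S|$, so we reach a screen after at most $\dim_GZ/\rho(G)$ steps.
\end{proof}

If $G$ is infinite and $H=1$, then $\dim_GZ=|S|-1-b_1^{(2)}(G)$. So an infinite left-orderable group with $n$ generators has a screen of at most $n-1-b_1^{(2)}(G)$ relations, whether or not it is finitely presented.

\subsection{The resistance pseudometric}
We now apply the length--area method.

\begin{pro}\label{hyperbolic}
If $\mathcal C$ is a screen, then $(V,R)$ is $\delta$-hyperbolic, where $\delta=\sum_{\gamma\in\mathcal C}\ell(\gamma)^2$.
\end{pro}
\begin{proof}
Let $p,x,y,z\in V$. Put $m=\min\{(x|y)_p,(y|z)_p\}$ and $D=m-(x|z)_p$. We have to show that $D\le\delta$, so we may assume that $D>0$. Consider the functions
\[
f=u_{x,p}\quad\text{and}\quad h=u_{y,p}-u_{x,p}.
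\]
The function $h$ differs from $u_{y,x}$ by a constant. By Lemma \ref{potential}, $f(v)=(x|v)_p$ and $h(v)=(y|v)_p-(x|v)_p$ for all $v\in V$. Moreover, $f$ is largest at $x$, while $h$ is smallest at $x$ and largest at $y$. Therefore
\begin{align*}
f(p)\le f(z)&=m-D, & f(x)\ge f(y)&\ge m,\\
h(x)\le h(p)&=0, & h(y)\ge h(z)&\ge D.
\end{align*}

Let $0<\varepsilon<D/2$. By Lemma \ref{potential}(1), there are paths
\begin{itemize}
\item from $p$ to $x$ inside $\{h<\varepsilon\}$;
\item from $x$ to $y$ inside $\{f>m-\varepsilon\}$;
\item from $y$ to $z$ inside $\{h>D-\varepsilon\}$;
\item from $z$ to $p$ inside $\{f<m-D+\varepsilon\}$.
\end{itemize}
Let $\sigma$ be their concatenation, and put
\[
F=(f_1,f_2)=\big(f^{[m-D+\varepsilon,\,m-\varepsilon]},\ h^{[\varepsilon,\,D-\varepsilon]}\big).
\]
This is a Dirichlet map into a square of side $D'=D-2\varepsilon$. It sends $p,x,y,z$ to the four corners in counterclockwise order, and it sends the four paths into the four sides. Hence $w_F(\sigma,q)=1$ for every interior point $q$ of the square.

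Since $\mathcal C$ is a screen, the rectangles $B_F(g\gamma)$ with $g\in G$ and $\gamma\in\mathcal C$ cover almost all of the square. By Lemma \ref{area} and Lemma \ref{potential}(2),
\[
(D')^2\le\delta\,\|df_1\|\,\|df_2\|\le\delta D'.
\]
Letting $\varepsilon$ tend to $0$, we obtain $D\le\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{alternative}}
By Theorem \ref{screen} and Proposition \ref{hyperbolic}, $(V,R)$ is $\delta$-hyperbolic for some $\delta$. For each $g\in G$ choose a path $\pi_g$ from $o$ to $go$. The following three claims cover all possibilities for the action of $L$ on $(V,R)$.

\begin{claim}
If the orbit $Lo$ is bounded, then {\rm(1)} holds.
\end{claim}
\begin{proof}\renewcommand\qedsymbol{$\diamond$}
Put $c(g)=P[\pi_g]$. Since $P$ annihilates closed paths, $c(gh)=c(g)+gc(h)$. The norm $\|c(g)\|=R(o,go)^{1/2}$ is bounded on $L$. So the affine isometric action of $L$ on $\ell^2(E)$ defined by $c$ has a fixed point. This means that there is $\xi\in\ell^2(E)$ with $c(g)=(g-1)\xi$ for all $g\in L$.

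Regard the elements of $\ell^2(E)=\ell^2(G)^S$ as rows over $\UU(G)$. Then $P$ is right multiplication by a projection $\mathbf p\in\mathrm{Mat}_S(\mathcal N(G))$, and $1-\mathbf p$ is the supremum of the right support projections of the rows $[\gamma]$, where $\gamma$ is a closed path.

Let $b\colon G\to\UU(G)$ be a cocycle that vanishes on $H$. It is constant on each coset $gH$, and $b(gs)-b(g)=gb(s)$. So the column $\mathbf b=(b(s))_{s\in S}$ satisfies $[\pi_g]\mathbf b=b(g)$ for all $g\in G$, and $[\gamma]\mathbf b=0$ for every closed path $\gamma$. The latter condition gives $(1-\mathbf p)\mathbf b=0$. Thus, for $g\in L$,
\[
b(g)=[\pi_g]\,\mathbf p\,\mathbf b=c(g)\,\mathbf b=(g-1)\,\xi\mathbf b.\qedhere
\]
\end{proof}

\begin{claim}
If $Lo$ is unbounded and $L$ has no loxodromic element, then {\rm(2)} holds.
\end{claim}
\begin{proof}\renewcommand\qedsymbol{$\diamond$}
Let $A>0$ and put $N=2A+4\delta+1$. Choose $k\in L$ with $|k|\ge2N$, and define
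\[
\chi=1-A^{-1}\,u_{ko,o}^{[0,A]}.
\]
Then $\chi(o)=1$, and $\|d\chi\|^2\le1/A$ by Lemma \ref{potential}(2). By \eqref{pathbound}, for every $t\in G$,
\begin{equation}\label{energy}
\sum_{g\in G}\big(\chi(gto)-\chi(go)\big)^2\le\ell(\pi_t)^2/A.
\end{equation}

Let $g\in L$. If $|g|\ge N$, then $u_{ko,o}(go)=(k|g)>A$ by Lemma \ref{nolox}, and so $\chi(go)=0$. If $|g|<N$, then $|gk|\ge|k|-|g|>N$, and so $\chi(gko)=0$. In both cases $\chi(go)^2\le(\chi(gko)-\chi(go))^2$. By \eqref{energy} with $t=k$, the function $g\mapsto\chi(go)$ belongs to $\ell^2(L)$. It is equal to $1$ on $L\cap H$, so $L\cap H$ is finite.

Now let $L_0\le L$ be generated by a finite set $S_0$. The restriction of our function to $L_0$ is square-summable and takes the value $1$ at the identity. By \eqref{energy}, its energy on the Cayley graph of $(L_0,S_0)$ is at most $\sum_{t\in S_0}\ell(\pi_t)^2/A$. The energy is continuous on $\ell^2(L_0)$, and $A$ is arbitrary. Hence there are finitely supported functions on $L_0$ that have value $1$ at the identity and arbitrarily small energy. This means that the Cayley graph of $L_0$ is recurrent \cite[Theorem 2.12]{Wo00}. By a theorem of Varopoulos \cite[Theorem 3.24]{Wo00}, a group with a recurrent Cayley graph is virtually free abelian of rank at most $2$.
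\end{proof}

\begin{claim}
If $L$ has a loxodromic element, then {\rm(2)} or {\rm(3)} holds.
\end{claim}
\begin{proof}\renewcommand\qedsymbol{$\diamond$}
Let $h\in L$ be loxodromic. Given $r>0$, we have $R(o,h^no)>2r$ for large $n$. By Lemma \ref{wpd} and Proposition \ref{criterion}, $L$ is acylindrically hyperbolic or virtually cyclic. In the second case $L\cap H$, which is the stabilizer of $o$ in $L$, has infinite index in $L$ and is therefore finite.
\end{proof}

This completes the proof of Theorem \ref{alternative}. \qed

\subsection{Proof of Theorem \ref{main} and of the corollaries}
Let $G$ be a finitely generated group with a rank gap and with $b_1^{(2)}(G)>0$. Apply Theorem \ref{alternative} with $H=1$ and $L=G$. In case (1) we have $H^1(G,\UU(G))=0$, and in case (2) the group $G$ is amenable. Each of these implies that $b_1^{(2)}(G)=0$. So $G$ is acylindrically hyperbolic. This proves Corollary \ref{small} and, by Lemma \ref{gap}, Theorem \ref{main}.

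An acylindrically hyperbolic group is SQ-universal and has infinite-dimensional second bounded cohomology with real coefficients (see \cite[Section 8]{Os16}). So Corollary \ref{simple} follows from Theorem \ref{main}.

To prove Corollary \ref{dense}, take $L=G$. Case (2) is excluded because $H$ is infinite. In case (1), a cocycle that vanishes on $H$ has the form $g\mapsto(g-1)\zeta$, where $h\zeta=\zeta$ for all $h\in H$. The left support projection of $\zeta$ is then an $H$-invariant vector of $\ell^2(G)$, so it is zero. Hence $\zeta=0$, and $H$ is $L^2$-dense. \qed

\section{Final comments}\label{final}
We have not been able to replace left-orderability in Theorem \ref{main} by torsion-freeness. The rank gap is used only in Theorem \ref{screen}, and only for the elements $\sum_gw_F(g\sigma,q)\,g$. In the examples of \cite{Os09,OT13} there are infinitely many relations that cost very little dimension because they are large powers. We expect that torsion is the only source of this behaviour.

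\begin{Conj}
Every Cayley graph of a finitely generated torsion-free group has a screen.
\end{Conj}

By Section \ref{proofs}, this would imply that every finitely generated torsion-free group with $b_1^{(2)}>0$ is acylindrically hyperbolic.

We also do not prove any case of the Atiyah conjecture. For a left-orderable group, each step in the proof of Theorem \ref{screen} raises the dimension by exactly $1$. So the screen $\mathcal C$ constructed there satisfies $\dim_GZ_{\mathcal C}=|\mathcal C|$. The proof does not show that $Z_{\mathcal C}=Z$, because it gives no control over relations that winding numbers fail to detect.

\begin{Problem}
Show that the first $L^2$-Betti number of a finitely generated left-orderable group is an integer.
\end{Problem}

\begin{thebibliography}{JKS26}

\bibitem[Ah73]{Ah73}
L.~V. Ahlfors, \emph{Conformal invariants: topics in geometric function theory}, McGraw-Hill, 1973.

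\bibitem[FL26]{FL26}
S.~P. Fisher and Y.~Lodha, \emph{A note on normal generation and the first $\ell^2$-Betti number}, arXiv:2608.25988.

\bibitem[Gr87]{Gr87}
M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, Math. Sci. Res. Inst. Publ., vol.~8, Springer, 1987, pp.~75--263.

\bibitem[Ja24]{Ja24}
A.~Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, arXiv:2403.09515.

\bibitem[JKS26]{JKS26}
A.~Jaikin-Zapirain, M.~Kudlinska and P.~S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

\bibitem[JL20]{JL20}
A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020), 1741--1793.

\bibitem[La13]{La13}
U.~Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. \textbf{5} (2013), 297--331.

\bibitem[Li92]{Li92}
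P.~A. Linnell, \emph{Zero divisors and $L^2(G)$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{315} (1992), 49--53.

\bibitem[LP16]{LP16}
R.~Lyons and Y.~Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem[Lu02]{Lu02}
W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Os09]{Os09}
D.~Osin, \emph{$L^2$-Betti numbers and non-unitarizable groups without free subgroups}, Int. Math. Res. Not. (2009), 4220--4231.

\bibitem[Os15]{Os15}
D.~Osin, \emph{On acylindrical hyperbolicity of groups with positive first $\ell^2$-Betti number}, Bull. Lond. Math. Soc. \textbf{47} (2015), 725--730.

\bibitem[Os16]{Os16}
D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 851--888.

\bibitem[OT13]{OT13}
D.~Osin and A.~Thom, \emph{Normal generation and $\ell^2$-Betti numbers of groups}, Math. Ann. \textbf{355} (2013), 1331--1347.

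\bibitem[PT11]{PT11}
J.~Peterson and A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\bibitem[Wo00]{Wo00}
W.~Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
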